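# A two-moment theorem for products of non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the local eigenvalue statistics of a product of a fixed number of independent random matrices depend only on the first two moments of the entries. The result holds for real and complex entries with $4+\kappa$ moments, uniformly over the spectrum, and with a polynomial rate. In particular, the origin, bulk and edge limits found by Akemann and Burda for Gaussian products are universal. We also prove universality of the Meijer $G$-kernel for the smallest singular values. The proof is a direct comparison in which the fourth-order term cancels by symmetry.

## 1. Introduction and results

Fix $n\ge1$, $\mathbb F\in\{\mathbb R,\mathbb C\}$, $\kappa\in(0,1]$ and $K$. Let $X_1,\dots,X_n$ be $N\times N$ matrices whose entries $\xi$ are jointly independent, take values in $\mathbb F$, and satisfy

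$$\mathbb E\xi=0,\qquad \mathbb E|\xi|^2=1,\qquad \mathbb E|\xi|^{4+\kappa}\le K,\qquad \mathbb E\xi^2=0\ \text{ if }\mathbb F=\mathbb C .$$

The laws may be discrete and may depend on the position and on $N$. Put $P=X_1\cdots X_n$. We write $\mathbb E^{\rm Gin}$ when all entries are standard $\mathbb F$-Gaussians.

### Previous work

Akemann and Burda [AB] solved the complex Gaussian case (see also Liu–Wang [LW]). They found Ginibre statistics in the bulk and at the edge, and a new kernel at the origin for each $n$. They asked whether these limits persist for non-Gaussian entries.

The macroscopic density is universal [GT, OS], and local laws are known [Ne, GNT]. At the microscopic scale, the best result I know for $n\ge2$ is due to Kopel, O'Rourke and Vu [KOV]. It requires subgaussian entries and four matching moments. It excludes both the origin and the edge, which are left open there.

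For $n=1$, Tao and Vu [TV3] proved a four moment theorem. Moment matching was removed at the edge by Cipolloni–Erdős–Schröder [CES], and in the bulk by Maltsev–Osman [MO], Osman [O1] and Dubova–Yang [DY]. Osman [O2] reached $4+\kappa$ moments in the complex bulk. Vianna [V] treats the origin for a ratio of two matrices.

For the smallest singular values, Kuijlaars and Zhang [KZ] found the limit for complex Gaussian products. Tao and Vu [TV2] proved universality for $n=1$.

### Results

Let $\zeta_1,\dots,\zeta_{nN}$ be the roots of $\det(\zeta^n-P)$, that is, all $n$-th roots of the eigenvalues of $P$. They fill the disc of radius $\sqrt N$ with spacing of order one.

**Theorem 1 (eigenvalues).** There is $c=c(n,\kappa)>0$ with the following property. Fix $m$, $\Lambda$ and a disc $\mathbb D$ centred at $0$. Let $f_1,\dots,f_m$ be real functions supported in $\mathbb D$ with $\|f_r\|_{C^3}\le K$. Let $|w_r|\le\Lambda\sqrt N$, and set $\mathcal N_r=\sum_a f_r(\zeta_a-w_r)$. Then, uniformly in the $f_r$ and $w_r$,

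$$\big|\mathbb EF(\mathcal N_1,\dots,\mathcal N_m)-\mathbb E^{\rm Gin}F(\mathcal N_1,\dots,\mathcal N_m)\big|\le C\|F\|_{C^9}N^{-c}.\tag{1}$$

If each $X_j$ has i.i.d. entries whose law does not depend on $N$, the left side is also $O(N^{-c})$ for every fixed polynomial $F$.

Sums of product test functions over distinct $k$-tuples are polynomials in linear statistics. The last assertion therefore gives universality of all correlation functions.

**Theorem 2 (hard edge).** Let $s_a$ be the singular values of $P$. Then (1) also holds for $\mathcal N_r=\sum_af_r(Ns_a^2)$, where the $f_r$ are fixed, smooth, compactly supported in $[0,\infty)$ and constant near $0$.

**Corollary 3.** For $\mathbb F=\mathbb C$, the following converge in law to determinantal point processes.

1. *Origin.* The eigenvalues of $P$, with kernel
$$\frac1\pi\sqrt{G^{n,0}_{0,n}(\vec0\,|\,|z|^2)\,G^{n,0}_{0,n}(\vec0\,|\,|z'|^2)}\ \sum_{k\ge0}\frac{(z\bar z')^k}{(k!)^n}.$$
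2. *Bulk.* The points $\sqrt n(\zeta_a-\sqrt N\lambda)$ for fixed $0<|\lambda|<1$, with kernel $K_{\rm b}(z,z')=\pi^{-1}e^{z\bar z'-|z|^2/2-|z'|^2/2}$.
3. *Edge.* The points $\sqrt n(\bar\lambda\zeta_a-\sqrt N)$ for $|\lambda|=1$, with kernel $\frac12\operatorname{erfc}\big(\frac{z+\bar z'}{\sqrt2}\big)K_{\rm b}(z,z')$.
4. *Hard edge.* The points $Ns_a^2$ on $(0,\infty)$, with the Meijer $G$-kernel of [KZ].

For Gaussian entries these are the limits of [AB, LW, KZ], and (1) transfers them.

Theorem 1 also covers all intermediate locations. For real entries, such as random signs, it compares $P$ with real Ginibre products, including on the real axis. For $n=1$ it gives a proof of bulk universality that uses no Gaussian-divisible ensemble.

### The idea

Replacing one entry by a Gaussian changes a local statistic by about $N^{-3/2}$. A few entire rows and columns can therefore be made Gaussian at cost $N^{-1/2}$. So the ensemble is approximately invariant under rotations of boundedly many coordinates.

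This invariance removes the third-order term of the Lindeberg expansion. It also turns the fourth-order term into the square of the Laplacian in one row. In expectation, that Laplacian acts as a dilation of the row. Dilating a row of a matrix pencil does not move its zeros, and this leads to the cancellation in Section 5.

Several tools are borrowed:

- the linearization of [BJW] and Girko's Hermitization;
- the Bernoulli interpolation and self-consistent comparison of [KY];
- the use of Hessenberg forms for determinants, as in [TV3];
- the random-vector bound on an inverse from [SST].

The third-order gain is akin to the unmatched-index estimates of [SX]. Bourgade and Huang [BH] give a different direct route to Hermitian universality, by characterizing the limit through loop equations.

## 2. Setup

Constants may depend on all fixed parameters. An event has *overwhelming probability* if it fails with probability $O(N^{-D})$ for every $D$. We write $X\prec Y$ if, for every $\varepsilon>0$, $|X|\le N^\varepsilon Y$ with overwhelming probability, uniformly in the parameters.

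### Linearization and resolvent

Let $T=nN$. Split the coordinates of $\mathbb C^T$ into $n$ blocks of size $N$, indexed mod $n$, with projections $\Pi_j$. Let $B$ have block $(j,j+1)$ equal to $X_j/\sqrt N$ and all other blocks zero. Then $\det(\zeta-\sqrt NB)=\det(\zeta^n-P)$. "Unitary" means orthogonal when $\mathbb F=\mathbb R$. A *block unitary* is a unitary commuting with all $\Pi_j$.

For a $T\times T$ matrix $M$ with singular values $\sigma_a$, and $\eta>0$, put

$$G=\begin{pmatrix}-\mathrm i\eta&M\\M^*&-\mathrm i\eta\end{pmatrix}^{-1}=\begin{pmatrix}\mathrm iV&R^*\\R&\mathrm iW\end{pmatrix},\quad L=\log\det(M^*M+\eta^2),\quad \Gamma=1+\max_{x,y}|G_{xy}|.$$

Here $V=\eta(MM^*+\eta^2)^{-1}$, $W=\eta(M^*M+\eta^2)^{-1}$ and $R=(M^*M+\eta^2)^{-1}M^*$. Direct computation gives

$$MR=I-\eta V,\qquad RM=I-\eta W,\qquad VM=MW=\eta R^*,\tag2$$

$$dL=2\operatorname{Re}\operatorname{Tr}(R\,dM),\qquad dR=-R\,dM\,R+W\,dM^*\,V.\tag3$$

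Set $\delta=\kappa/12$. We use four elementary facts.

- **(F1)** $\Gamma\le1+1/\eta$. Derivatives of order $k\ge1$ in the entries of $M$ are $O(\Gamma^k)$ for $L$ and $O(\Gamma^{k+1})$ for $G_{xy}$.
- **(F2)** By the Ward identity, $\sum_y|G_{xy}|^2\le\Gamma/\eta$. Hence $|\partial_\eta G_{xy}|\le\Gamma/\eta$, and $\eta\Gamma$ is nondecreasing in $\eta$. Also $\#\{\sigma_a\le\eta\}\le2\eta\operatorname{Tr}W\le2T\eta\Gamma$.
- **(F3)** Suppose $\Gamma\le N^{\delta/4}$. Changing $O(1)$ entries of $M$ by $O(N^{-\delta})$ changes $L$ and each $G_{xy}$ by at most $1$, for large $N$. This follows from the resolvent identity.
- **(F4)** Suppose $M-M'$ has rank at most $k$. By interlacing, the counting functions of the singular values differ by at most $k$, and $|L-L'|\le k\log(1+\eta^{-2}\max(\|M\|,\|M'\|)^2)$.

We take $M=B-Z$, where the shift $Z$ lies in

$$\mathcal Z=\{\lambda I:|\lambda|\le\Lambda+1\}\cup\{Z_\circ\},\qquad Z_\circ=N^{-1/2}(I-\Pi_1),$$

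and write $L(Z,\eta)$ or $L(\lambda,\eta)$. The shift $Z_\circ$ is needed only for Theorem 2. Define

$$u(\lambda)=|\lambda|^2-1\ \ (|\lambda|\le1),\qquad u(\lambda)=\log|\lambda|^2\ \ (|\lambda|>1),\qquad u(Z_\circ)=-1.$$

The gradient of $u(\lambda)$ is Lipschitz, and $0\le\nabla^2u\le4$.

### Hybrids

Let $e=(a,b)$ range over the $nN^2$ random positions of $B$. *Truncation* replaces $B_e$ by $B_e\mathbf 1(|B_e|\le N^{-\delta})$. For $k=0,1,2$,

$$\mathbb E|B_e|^k\mathbf 1(|B_e|>N^{-\delta})\le KN^{5\delta-2-\kappa/2}=KN^{-2-\delta}.$$

So truncation changes $B$ with probability $O(N^{-\delta})$.

A *hybrid* is a matrix with independent entries, each having either the given truncated law or the truncated Gaussian law. Let $B^G$ be the all-Gaussian hybrid. In any hybrid, the first and second moments of $(\operatorname{Re}B_e,\operatorname{Im}B_e)$ agree with the Gaussian ones up to $O(N^{-2-\delta})$. Moreover

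$$\mathbb E|B_e|^3\lesssim N^{-3/2},\qquad\mathbb E|B_e|^4\lesssim N^{-2},\qquad\mathbb E|B_e|^5\lesssim N^{-2-\delta}.$$

Truncation leaves Gaussian entries unchanged with overwhelming probability. We ignore its effect on them in expectations of polynomially bounded functions.

## 3. Gaussian estimates

**Proposition 4.** Let $B$ be Gaussian. The following hold uniformly in $Z\in\mathcal Z$.

(a) $L(Z,1/N)-Tu(Z)\prec1$, and $\Gamma(Z,\eta)\prec1$ for $1/N\le\eta\le1$.

(b) Fix $\varepsilon\in(0,\frac12)$. If $Z=Z_\circ$, or $Z=\lambda I$ with $|\lambda|\ge N^{-1/2-\varepsilon}$, then
$$\mathbb P\big(\sigma_{\min}(B-Z)\le N^{-1-4n\varepsilon}\big)\lesssim N^{-\varepsilon}.$$

### 3.1 Upper bound on $L$

By Cauchy–Binet,

$$\det(M^*M+\eta^2)=\sum_{|I|=|J|}\eta^{2(T-|I|)}|\det M_{IJ}|^2.\tag4$$

A term in a minor of $B-\lambda$ uses $-\lambda$ on some set of indices, together with a partial matching of entries of $B$ that avoids this set. For fixed $I,J$ the matching determines the term. Distinct terms are therefore orthogonal.

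Suppose $N-m_j$ diagonal entries are used in block $j$, and $k_j$ entries of $X_j$. Counting the choices gives

$$\mathbb Ee^{L}=\sum_{m,k}\prod_j\binom N{m_j}|\lambda|^{2(N-m_j)}\binom{m_j}{k_j}\binom{m_{j+1}}{k_j}\frac{k_j!}{N^{k_j}}\,\eta^{2(m_j-k_j)}.$$

Put $d_j=N-m_j$, $a_j=m_j-k_j$ and $b_j=m_{j+1}-k_j$. Since $\sum a_j=\sum b_j$ and $m_j!/k_j!\le N^{a_j}$, the summand is at most

$$\prod_j\frac{N!}{N^N}\frac{(N|\lambda|^2)^{d_j}}{d_j!}\frac{(N\eta)^{a_j+b_j}}{a_j!\,b_j!}.$$

Summing over $d_j\le N$ and all $a_j,b_j$ gives $\mathbb Ee^L\lesssim N^{n/2}e^{Tu+2T\eta}$. The sum for $Z_\circ$ is dominated by the sum for $\lambda=N^{-1/2}$. By Markov's inequality, for every $\varepsilon>0$, with overwhelming probability

$$L(Z,\eta)\le Tu(Z)+2T\eta+N^\varepsilon.\tag5$$

### 3.2 Hessenberg form

Number the coordinates so that block $j$ is $\{t\equiv j \bmod n\}$. For $s=T,\dots,2$ in turn, conjugate $\sqrt NB$ by a unitary on the coordinates $\{t<s:t\equiv s-1\}$. Choose it to map the corresponding part of column $s$ to a positive multiple of $e_{s-1}$. This leaves the later columns unchanged and preserves the Gaussian law of the earlier ones.

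The result is a matrix $H$ with independent entries:

- $H_{ts}$ is a standard Gaussian if $s\le t$ and $s\equiv t+1$;
- $H_{t,t+1}=\chi_t$ is the norm of a standard Gaussian vector in $\mathbb F^{k_t}$, where $k_t=\lceil t/n\rceil$;
- all other entries vanish.

The conjugation fixes $e_T$. Let $\chi_T$ be one more independent variable of the same kind. Put $\zeta=\sqrt N\lambda$ and $\varrho=|\zeta|^2$.

### 3.3 Lower bound on $L$

Fix a small $\varepsilon>0$. We have $\mathbb E(\chi_t^2/k_t)^{-1/4}\le1+C/k_t$. By Markov's inequality, for any deterministic set of indices, with overwhelming probability

$$\sum_t\log(\chi_t^2/k_t)\ge-N^\varepsilon.\tag6$$

The variable $|\det(B-Z_\circ)|^2=|\det B|^2$ has the law of $\prod_{t\le T}(\chi_t^2/N)$. Hence $L(Z_\circ,1/N)\ge-T-N^\varepsilon$ with overwhelming probability.

Now let $Z=\lambda I$. Let $t_0$ be the largest $t\le T$ with $k_t\le\varrho-N^{2\varepsilon}$, or $0$ if there is none. Starting from the right, cut $(0,t_0]$ into intervals $(a,b]$ of length $\lfloor N^{-\varepsilon}(\varrho-k_b)\rfloor$, the last possibly shorter. The gap $\varrho-k_b$ grows by a factor at least $1+cN^{-\varepsilon}$ at each step. So there are $O(N^\varepsilon\log N)$ intervals.

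On one interval, let $d_t$ be the principal minor of $I-H/\zeta$ on $(a,t]$, with $d_a=1$. Expanding in the last row gives

$$d_t=d_{t-1}-\sum_{a<s\le t}\frac{H_{ts}}\zeta\Big(\prod_{s\le r<t}\frac{\chi_r}\zeta\Big)d_{s-1}.$$

This is a martingale in the filtration of rows. The variable $d_{s-1}$ is independent of the $\chi_r$ with $r\ge s$, and $\|\chi_r^2\|_{p/2}\le k_r+p$ for even $p$. Burkholder's inequality gives

$$\max_t\|d_t-1\|_p^2\le C_p\frac{b-a}\varrho\sum_{l\ge0}\Big(\frac{k_b+p}\varrho\Big)^l\max_t\|d_t\|_p^2\lesssim N^{-\varepsilon}\max_t\|d_t\|_p^2.$$

Thus $|d_b|\ge1/2$ with overwhelming probability.

Modify $H-\zeta$ by deleting $\chi_b$ at each right endpoint $b$. If $t_0<T$, also replace its last row by $e_{t_0+1}^{\mathsf T}$. This modification has rank $O(N^\varepsilon\log N)$. The new matrix is block triangular, and its determinant has modulus

$$|\zeta|^{t_0}\prod_{\text{intervals}}|d_b|\prod_{t_0<t<T}\chi_t .$$

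Only $O(N^{2\varepsilon})$ indices $t>t_0$ have $k_t<\varrho$. So (F4) and (6) give, with overwhelming probability,

$$L(\lambda,1/N)\ge\sum_{t\le T}\log\frac{\max(k_t,\varrho)}N-N^{3\varepsilon}\ge n\int_0^N\log\frac{\max(x,\varrho)}N\,dx-N^{3\varepsilon}.$$

The integral term equals $Tu(\lambda)$. Together with (5), this proves the first half of (a).

### 3.4 The bound on $\Gamma$

For $\eta\ge1/N$, the two bounds on $L$ give $L(Z,2\eta)-L(Z,\eta)\prec N\eta$. Each $\sigma_a\le\eta$ contributes at least $\log\frac52$ to this difference. Hence $\#\{\sigma_a\le\eta\}\prec N\eta$.

Conjugate $B$ by an independent Haar block unitary. This preserves its law and makes all coordinates of all singular vectors $\prec N^{-1/2}$. By the spectral theorem and a dyadic decomposition,

$$|G_{xy}|\prec N^{-1}\sum_a(\sigma_a+\eta)^{-1}\prec1 .$$

This completes (a).

### 3.5 The least singular value

First let $Z=\lambda I$. Define $x_1=1$ and, for $t\le T$,

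$$\chi_tx_{t+1}=\zeta x_t-\sum_{s\le t}H_{ts}x_s.\tag7$$

Then $(H-\zeta)(x_1,\dots,x_T)^{\mathsf T}=-\chi_Tx_{T+1}e_T$. Let $S_k=\sum_{t\le nk+1}|x_t|^2$, and let $q_k$ be the same sum restricted to $t\equiv1$. We show that $q_N$ is not much smaller than $S_N$.

Put $k_*=\min(N,\lceil4\varrho+N^\varepsilon\rceil)$. The leading $nk_*\times nk_*$ corner of $H$ is the Hessenberg model for factors of size $k_*$. So the first $nk_*$ rows, including $\chi_{nk_*}$, have squared operator norm $O(k_*)$ with overwhelming probability. By (7), the contribution to $S_{k_*}$ of residue class $j\in\{2,\dots,n\}$ is then at most $Ck_*/\varrho\lesssim N^{3\varepsilon}$ times that of class $j+1$. Therefore

$$S_{k_*}\lesssim N^{3(n-1)\varepsilon}q_{k_*}.\tag8$$

Let $\mathbb E'$ denote expectation given these rows. Put $s_k=\mathbb E'S_k$, $a_{k_*}=S_{k_*}$, and $a_k=s_k-s_{k-1}$ for $k>k_*$. Take second moments in (7), use $\mathbb E\chi_t^{-2}\le1/(k_t-2)$, and sum over the $n$ indices with $k_t=k$. This gives

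$$(k-2-\varrho)a_k\le\varrho a_{k-1}+s_{k-1}.$$

Since $k\ge4\varrho$, the quantity $y_k=s_k+(4\varrho/k)a_k$ satisfies

$$y_k\le\Big(1+\frac1k+\frac{C(1+\varrho)}{k^2}\Big)y_{k-1}.$$

Thus $\mathbb E'S_N\lesssim(N/k_*)S_{k_*}$.

Conditionally on the preceding rows, $q_k/q_{k-1}=1+|b+g|^2/\chi_{nk}^2$. Here $b$ is a constant and $g$ is a centred planar Gaussian, possibly degenerate, with $\mathbb E|g|^2=1$. By Anderson's inequality, the conditional mean of $q_{k-1}/q_k$ is at most

$$\mathbb E(1+|g|^2/\chi_{nk}^2)^{-1}\le1-\frac1k+\frac C{k^2}.$$

Hence $\mathbb E'(q_{k_*}/q_N)\lesssim k_*/N$. Two applications of Markov's inequality and (8) give $S_N\lesssim N^{(3n-1)\varepsilon}q_N$ with probability $1-O(N^{-\varepsilon})$.

At $t=T$, the Gaussian sum in (7) has conditional variance $q_{N-1}$. So $q_N\le2N^{2\varepsilon}|\chi_Tx_{T+1}|^2$ with probability $1-O(N^{-\varepsilon})$. Consequently, with such probability,

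$$\|(\sqrt NB-\zeta)^{-1}e_T\|\lesssim N^{(3n+1)\varepsilon/2}.$$

By cyclic and unitary invariance, $e_T$ may be replaced by an independent uniform unit vector $\theta$ in any block $j$. For any matrix $Y$, projecting on a top singular vector of $Y\Pi_j$ shows

$$\mathbb P\big(\|Y\theta\|<N^{-1/2-\varepsilon}\|Y\Pi_j\|\big)\lesssim N^{-\varepsilon}.\tag9$$

So $\|(B-\lambda)^{-1}\|\lesssim N^{1+3n\varepsilon}$ with probability $1-O(N^{-\varepsilon})$, as required.

Now let $Z=Z_\circ$ and $\hat X_j=X_j/\sqrt N$. Solving $(B-Z_\circ)x=y$ block by block shows that the nonzero blocks of the inverse are

$$N^{-(k-1)/2}\hat X_{j+k-1}^{-1}\cdots\hat X_j^{-1},\qquad1\le j\le j+k-1\le n.\tag{10}$$

The variable $\|X_j^{-1}e_1\|^{-1}$ is the modulus of a standard Gaussian. By (9) and the counting bound of Section 3.4 at $\lambda=0$, we get $\|\hat X_j^{-1}\|_{\rm HS}^2\le N^{2+3\varepsilon}$ with probability $1-O(N^{-\varepsilon})$.

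Given the singular values of all factors, unitary invariance shows that the expected squared Hilbert–Schmidt norm of (10) is $N^{-2(k-1)}\prod_{l=j}^{j+k-1}\|\hat X_l^{-1}\|_{\rm HS}^2$. On the event above this is at most $N^{2+3n\varepsilon}$. Markov's inequality completes (b). ∎

## 4. Comparison and a priori bounds

Write $\partial_e$ for the derivative in the real or imaginary part of $B_e$, and $\partial_e^k$ for any product of $k$ of these. Upper bounds involving $\partial_e^k$ are understood to be summed over these choices.

For a function $\Theta$, define

$$[\Theta]=\max\ \mathbb E\sup|\partial_{e_1}\cdots\partial_{e_k}\Theta|.$$

The maximum is over hybrids, $1\le k\le9$, and positions $e_1,\dots,e_k$. The supremum is over all values of modulus at most $N^{-\delta}$ at these positions.

By Taylor's formula, two hybrids that differ only at $e$ satisfy

$$|\mathbb E\Theta(B)-\mathbb E\Theta(B')|\lesssim N^{-3/2}\max_{1\le k\le3}\mathbb E\sup_{B_e}|\partial_e^k\Theta|.\tag{11}$$

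**Lemma 5.** Suppose $\Theta(SBS)=\Theta(B)$ for all diagonal sign matrices $S$. Then every hybrid $B$ satisfies

$$|\mathbb E\Theta(B)-\mathbb E\Theta(B^G)|\lesssim N^{-\delta}[\Theta]+\max_{B'\text{ hybrid}}N^{-2}\sum_e|\mathbb E\partial_e^4\Theta(B')|.$$

*Proof.* Draw each entry independently from $B$ with probability $t$, and from $B^G$ otherwise. The $t$-derivative of the expectation is an average over hybrids $B'$ of a sum over $e$. The $e$-th term is the effect of exchanging the two laws at position $e$ of $B'$.

Expand to fourth order at $B_e=0$. Orders one and two and the remainder contribute $O(N^{-2-\delta}[\Theta])$. Restoring the entry $B'_e$ changes the expected third and fourth derivatives by $O(N^{-1}[\Theta])$ and $O(N^{-1/2}[\Theta])$ respectively. So the $e$-th term is at most a constant times

$$N^{-3/2}|\mathbb E\partial_e^3\Theta(B')|+N^{-2}|\mathbb E\partial_e^4\Theta(B')|+N^{-2-\delta}[\Theta].$$

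Diagonal positions occur only for $n=1$ and contribute $O(N^{-1/2}[\Theta])$ in total. It remains to show $\mathbb E\partial_e^3\Theta(B')=O(N^{-1}[\Theta])$ for $e=(a,b)$ with $a\ne b$.

Let $I_a$ be the set of positions in row $a$ or column $a$. Let $\phi(I)$ be the expectation of $\partial_e^3\Theta$ after the entries of $B'$ in $I$ are made Gaussian. The function $\partial_e^3\Theta$ is odd under conjugation by the sign change at $a$, and also at $b$. Hence

$$\phi(I_a)=\phi(I_b)=\phi(I_a\cup I_b)=0.$$

The expression $\phi(I_a\cap I_b)-\phi(I_a)-\phi(I_b)+\phi(I_a\cup I_b)$ telescopes into $O(N^2)$ double differences. Each is $O(N^{-3}[\Theta])$, by the Taylor bound (11) applied in both variables. Finally $|I_a\cap I_b|\le2$, so $\phi(\emptyset)=\phi(I_a\cap I_b)+O(N^{-3/2}[\Theta])$. ∎

**Proposition 6.** Uniformly over hybrids,

$$\sup_{Z\in\mathcal Z}\Gamma(Z,\eta)\prec1+\frac1{N\eta}\qquad(N^{-2}\le\eta\le1),$$

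$$\sup_{Z\in\mathcal Z}|L(Z,\eta)-Tu(Z)|\prec1\qquad(N^{-2}\le\eta\le N^{-1}).$$

*Proof.* It suffices to treat each $Z$ separately, since the supremum then follows from a polynomially fine net.

Fix $\gamma>0$ and put $\theta=\min(\gamma,\delta)/100$. Suppose that at some $\eta\ge N^{-1+\gamma}$ we know $\Gamma\prec N^\theta$ for all hybrids. Let $\Theta=|G_{xy}|^{2p}$ and $\mu=1+\max_B\mathbb E\Theta(B)$. By (F1) and (F3), $[\Theta]\lesssim N^{36\theta}\mu$.

For $e=(a,b)$, every term of $\partial_e^4\Theta$ contains a differentiated resolvent entry. Therefore

$$|\partial_e^4\Theta|\lesssim\Gamma^7(|G_{xa}|+|G_{x,T+b}|)(1+\Theta).$$

By (F2), the average of the right side over $e$ is $O(\Gamma^8(N\eta)^{-1/2}(1+\Theta))$. Lemma 5 now gives

$$\mu\le1+\mathbb E\Theta(B^G)+C\big(N^{36\theta-\delta}+N^{16\theta-\gamma/2}\big)\mu .$$

The last term can be absorbed. Since $p$ is arbitrary, Proposition 4(a) gives $\Gamma\prec1$ at this $\eta$. By (F2), $\Gamma\prec N^\theta$ then holds down to $N^{-\theta}\eta$.

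Starting at $\eta=1$, finitely many such steps reach $N^{-1+\gamma}$. As $\gamma$ is arbitrary, (F2) gives the first claim.

Next take $\Theta=(L(Z,1/N)-Tu(Z))^{2p}$ and define $\mu$ as before. Now $[\Theta]\lesssim N^\varepsilon\mu^{1-1/(2p)}$ for every $\varepsilon>0$. Lemma 5 and Proposition 4(a) give $\mu\lesssim N^\varepsilon\mu^{1-1/(2p)}$. This proves the second claim at $\eta=1/N$. For smaller $\eta$, integrate $\partial_\eta L=2\operatorname{Tr}W\le2n\Gamma(Z,1/N)/\eta$. ∎

By (F2), Proposition 6 implies $\#\{\sigma_a\le t\}\prec1+Nt$. Hence, for fixed $k\ge2$,

$$\sum_a\sigma_a^{-k}\prec\sigma_{\min}^{-k}+N^k.\tag{12}$$

## 5. The fourth-order term cancels

Let $\tau>0$ and $\eta_0=N^{-1-\tau}$. An *observable* is a function

$$\ell=\int L(\lambda,\eta)\,d\nu(\lambda,\eta),$$

where $\nu$ is a real signed measure on $\mathbb C\times\{\eta_0,2\eta_0\}$ of **total mass zero**. We require its two components to have densities of the form $N\psi(\sqrt N\lambda-w)$ with a common $|w|\le\Lambda\sqrt N$. The two functions $\psi$ have bounded support and bounded $C^1$ norm.

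**Proposition 7.** There is $\tau_0=\tau_0(\kappa)\in(0,\delta)$ such that the following holds for $\tau\le\tau_0$. Let $\Phi=F(\ell_1,\dots,\ell_m)$, where the $\ell_r$ are observables and the derivatives of $F$ of orders $1$ to $9$ are bounded by $1$. Then every hybrid satisfies

$$|\mathbb E\Phi(B)-\mathbb E\Phi(B^G)|\lesssim N^{-\delta/2}.$$

*Proof.* In this proof, $C$ in an exponent is an absolute constant, and $a\approx b$ means $|a-b|\lesssim N^{-1/2+C\tau}$.

Extend $\Phi$ to a function $\Phi(B,A)$, for $A\in\mathbb F^{T\times T}$, by taking $M=B-\lambda A$. All derivatives are evaluated at $A=I$. By Proposition 6 and (F1), the derivatives of $\Phi$ of orders $1$ to $9$ in the entries of $B$ and $A$ are $O(N^{C\tau})$ with overwhelming probability. They are always $O(N^C)$. By (F3), $[\Phi]\lesssim N^{C\tau}$.

By Lemma 5, it suffices to prove

$$\mathbb E\partial_e^4\Phi\approx0\tag{13}$$

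for every hybrid and every off-diagonal position $e$. Let $e$ lie in row $i$, and let $i$ lie in block $j$.

We repeatedly use the following **symmetry principle**. By (11), making boundedly many rows and columns Gaussian changes the expectation of a derivative of $\Phi$ of order at most four by $\approx0$. So a fixed linear relation between such expectations that holds when these rows and columns are Gaussian holds up to $\approx$ for every hybrid.

**Step 1: reduction to a row Laplacian.** Let $x_\alpha$, $1\le\alpha\le\beta N$, be the real coordinates of the random entries in row $i$, where $\beta=\dim_{\mathbb R}\mathbb F$. Put

$$\Delta=\frac1{\beta N}\sum_\alpha\partial_\alpha^2,\qquad\mathcal R=\sum_\alpha x_\alpha\partial_\alpha .$$

We have $\Phi(UBU^*,UAU^*)=\Phi(B,A)$ for block unitaries $U$. By the symmetry principle, $\mathbb E\partial_v^4\Phi$ has the same value $\mathcal T$, up to $\approx$, for all unit directions $v$ supported on at most two off-diagonal positions of row $i$.

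Take $v=(e_\alpha\pm e_{\alpha'})/\sqrt2$ and add the two relations. This gives $\mathbb E\partial_\alpha^2\partial_{\alpha'}^2\Phi\approx\mathcal T/3$ for $\alpha\ne\alpha'$. The pairs not covered form a fraction $O(1/N)$, so

$$\mathcal T\approx3\,\mathbb E\Delta^2\Phi.\tag{14}$$

By polarization, (13) follows once we show $\mathbb E\Delta^2\Phi\approx0$.

**Step 2: dilating the row.** Let $\Theta$ be $\Phi$ or one of its derivatives of order at most two. Taylor's formula gives

$$\mathbb Ex_\alpha\partial_\alpha\Theta=(\beta N)^{-1}\mathbb E\partial_\alpha^2\Theta+O(N^{-3/2+C\tau}).$$

Summing over $\alpha$,

$$\mathbb E\Delta\Theta\approx\mathbb E\mathcal R\Theta.\tag{15}$$

Let $E_{ab}$ denote the matrix units, and take $A=e^{sE_{ii}}$. Then $\mathcal R+\partial_s$ is the derivative in the direction $dM=E_{ii}M$. By (2) and (3),

$$(\mathcal R+\partial_s)L=2-2\eta V_{ii}.\tag{16}$$

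The constant integrates to zero against each $\nu_r$. So $(\mathcal R+\partial_s)\Phi$ and its first two derivatives are $O(N^{-1+C\tau})$ with overwhelming probability.

Now use $\mathcal R\Delta=\Delta(\mathcal R-2)$, and the fact that $\partial_s$ commutes with $\mathcal R$ and $\Delta$. Applying (15) and (16) alternately,

$$\mathbb E\Delta^2\Phi\approx\mathbb E\Delta(\mathcal R-2)\Phi\approx-\mathbb E\Delta(\partial_s+2)\Phi\approx-\mathbb E\mathcal R(\partial_s+2)\Phi\approx\mathbb E\,\partial_s(\partial_s+2)\Phi .$$

Let $h(A)=\mathbb E\Phi(B,A)$, and let $D_{ab}$ be the derivative in $A$ in the real direction $E_{ab}$. We have shown

$$\mathbb E\Delta^2\Phi\approx(D_{ii}^2+3D_{ii})h.\tag{17}$$

**Step 3: separating the repeated index.** Let $k\ne i$ lie in block $j$. Suppose rows and columns $i,k$ are Gaussian, and let $U$ be a unitary acting on these two coordinates. Then

$$h(UAU^*)=h(A),\qquad h(U)=h(I).$$

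The second identity holds because $B-\lambda U=U(U^{-1}B-\lambda)$, and $U^{-1}B$ has the law of $B$.

Apply the first identity to a rotation by $\pi/4$. Differentiate the second twice along $U=e^{\theta(E_{ik}-E_{ki})}$. By the symmetry principle, every hybrid satisfies

$$(D_{ii}-D_{kk})^2h\approx(D_{ik}+D_{ki})^2h,\qquad(D_{ik}-D_{ki})^2h\approx(D_{ii}+D_{kk})h .$$

Conjugation by permutations shows that each term here is, up to $\approx$, independent of the choice of distinct $i,k$ in the block. Combining the two relations with (17) gives

$$\mathbb E\Delta^2\Phi\approx(4D_{kk}+D_{ii}D_{kk}+2D_{ik}D_{ki})h.\tag{18}$$

We may average each term over its indices. Including the terms with $i=k$ changes an average by $\approx0$. All pointwise bounds in the next two steps hold with overwhelming probability.

**Step 4: the diagonal terms.** For real diagonal $A$, put $t_j=\lambda\operatorname{Tr}(\Pi_jAR)$. Using $\lambda A=B-M$, $\Pi_jB=B\Pi_{j+1}$ and (2),

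$$t_j-t_{j+1}=\eta\operatorname{Tr}(\Pi_jV-\Pi_{j+1}W),\qquad\sum_jt_j=-\lambda\partial_\lambda L .$$

Therefore

$$t_j=-\frac\lambda n\partial_\lambda L+r_j,\qquad|r_j|+|D_{ii}r_j|\lesssim N^{C\tau}.\tag{19}$$

Let $v=L(\cdot,\eta)-Tu$, so that $\sup|v|\prec1$. By (4), $L$ is subharmonic in $\lambda$, and hence $\nabla^2v\ge-4T$. Take a smooth cutoff $\varphi\ge0$ at scale $N^{-1/2}$ that equals $1$ on the support of $\nu_r$. Then

$$\int\varphi|\nabla^2v|\le\int v\nabla^2\varphi+8T\int\varphi\prec1,$$

$$\int\varphi|\nabla v|^2=\frac12\int v^2\nabla^2\varphi-\int\varphi v\nabla^2v\prec1 .$$

By Cauchy–Schwarz, $\int|\nabla v|\,d|\nu_r|\prec\sqrt N$. Since $\nabla u$ is Lipschitz, (19) provides a constant $c_r=O(N)$ with

$$\int|t_j-c_r|\,d|\nu_r|\lesssim N^{1/2+C\tau}.\tag{20}$$

Let $\mathcal S=\sum_kA_{kk}D_{kk}$, summed over block $j$. Then $\mathcal SL=-2\operatorname{Re}t_j$. Since $\nu_r$ has mass zero, (20) gives $|\mathcal S\ell_r|\lesssim N^{1/2+C\tau}$.

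The same bound holds for $D_{ii}\mathcal S\ell_r$. Indeed, use (19) and integrate by parts in $\lambda$. Differentiating the density of $\nu_r$ costs a factor $\sqrt N$, while $|D_{ii}L|\lesssim N^{C\tau}$.

By the chain rule,

$$D_{kk}h\approx N^{-1}\mathcal Sh\approx0,\qquad D_{ii}D_{kk}h\approx N^{-1}D_{ii}\mathcal Sh\approx0 .$$

**Step 5: the exchange term.** Let a prime on a matrix denote evaluation at $(\lambda',\eta')$, and let $F_r,F_{rs}$ be the partial derivatives of $F$. By (3), $D_{ik}D_{ki}\Phi=2\operatorname{Re}(\Xi_{ik}+\Upsilon_{ik})$, where

$$\Xi_{ik}=-\sum_rF_r\int\lambda^2R_{ii}R_{kk}\,d\nu_r+\sum_{r,s}F_{rs}\iint\lambda\lambda'R_{ki}R'_{ik}\,d\nu_r\,d\nu_s,$$

$$\Upsilon_{ik}=\sum_rF_r\int|\lambda|^2W_{ki}V_{ki}\,d\nu_r+\sum_{r,s}F_{rs}\iint\lambda\bar\lambda'R_{ki}\overline{R'_{ik}}\,d\nu_r\,d\nu_s .$$

Sum over $i,k$ in block $j$. The first integral in $\Xi$ becomes $\int t_j^2\,d\nu_r=\int(t_j^2-c_r^2)\,d\nu_r$. This is $O(N^{3/2+C\tau})$, by (20) and $|t_j|\lesssim N^{1+C\tau}$.

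For the other terms, let $\omega^n=1$ and $\Omega=\sum_l\omega^l\Pi_l$. Since $B\Omega=\omega\Omega B$, we have $M\Omega-\omega\Omega M'=(\omega\lambda'-\lambda)\Omega$. By (2),

$$(\omega\lambda'-\lambda)R\Omega R'=(I-\eta W)\Omega R'-\omega R\Omega(I-\eta'V'),$$

$$(\omega\lambda'-\lambda)V\Omega W'=\eta R^*\Omega W'-\omega\eta'V\Omega R'^*.$$

The entries of both right sides are $O(N^{C\tau})$, because $N\eta,N\eta'\le2$. Each $\Pi_j$ is a linear combination of the $n$ matrices $\Omega$. Thus

$$|\operatorname{Tr}\Pi_jR\Pi_jR'|+|\operatorname{Tr}\Pi_jV\Pi_jW'|\lesssim N^{1+C\tau}\sum_\omega\min\big(N,|\lambda-\omega\lambda'|^{-1}\big).\tag{21}$$

The right side integrates to $O(N^{3/2+C\tau})$ against $d|\nu_r|(\lambda)$, for each fixed $\lambda'$. The same holds when $\lambda'=\bar\lambda$, since $|\lambda-\omega\bar\lambda|$ is twice the distance from $\lambda$ to a line. In particular, the average of $\mathbb E\,\Xi_{ik}$ is $\approx0$.

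If $\mathbb F=\mathbb R$, then $\overline{R(\lambda')}=R(\bar\lambda')$ and $V(\lambda)^{\mathsf T}=V(\bar\lambda)$. So (21) shows that the average of $\mathbb E\Upsilon_{ik}$ is also $\approx0$.

If $\mathbb F=\mathbb C$, conjugate by the phase $\mathrm i$ at coordinate $i$. This replaces the directions $(E_{ik},E_{ki})$ by $(\mathrm iE_{ik},-\mathrm iE_{ki})$. By (3), the second derivative in these directions is $2\operatorname{Re}(\Xi_{ik}-\Upsilon_{ik})$. The symmetry principle gives $\mathbb E\operatorname{Re}\Upsilon_{ik}\approx0$ for $i\ne k$.

In both cases $D_{ik}D_{ki}h\approx0$. All three terms of (18) are therefore $\approx0$, which proves (13). ∎

## 6. Proof of Theorem 1

Put $\tau=\tau_0/2$, $\varepsilon=\tau/(4n+1)$ and $\eta_0=N^{-1-\tau}$.

### Bounded $F$

At a cost $O(N^{-\delta})$ we may truncate, so that $B$ is a hybrid. Fix one pair $(f,w)=(f_r,w_r)$, and write $\lambda=(w+z)/\sqrt N$. Since $L(\lambda,0)=\log|\det(B-\lambda)|^2$,

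$$\mathcal N_r=\frac1{4\pi}\int\nabla^2f(z)\,L(\lambda,0)\,d^2z .$$

Replacing $0$ by $\eta_0$ defines an observable $\ell_r$. In view of Proposition 7, it suffices to show that, with probability $1-O(N^{-\varepsilon/4})$,

$$\int_{\mathbb D}\big(L(\lambda,\eta_0)-L(\lambda,0)\big)\,d^2z\lesssim N^{-\varepsilon/10}.\tag{22}$$

Define

$$Y(Z)=L(Z,2\eta_0)-L(Z,\eta_0)=\sum_a\log\Big(1+\frac{3\eta_0^2}{\sigma_a^2+\eta_0^2}\Big).$$

If $\sigma_{\min}\le\eta_0$, then $Y\ge\log\frac52$. Otherwise, termwise comparison gives $0\le L(Z,\eta_0)-L(Z,0)\le Y$.

We always have $Y\le T\log4$, and $Y\prec1$ by Proposition 6. On the event $\sigma_{\min}\ge N^{-1-4n\varepsilon}$, (12) gives $Y\prec N^{-2\varepsilon}$. So for $B^G$ and the shifts in Proposition 4(b),

$$\mathbb EY(Z)\lesssim N^{-\varepsilon/2}.\tag{23}$$

The excluded values of $z$ have area $O(N^{-2\varepsilon})$. For a smooth cutoff $\psi\ge\mathbf 1_{\mathbb D}$, the integral $\int\psi Y\,d^2z$ is an observable. Proposition 7 with $F(x)=x$ therefore gives $\mathbb E\int_{\mathbb D}Y\lesssim N^{-\varepsilon/2}$ for $B$ as well.

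Thus $\int_{\mathbb D}Y\le N^{-\varepsilon/4}$ with probability $1-O(N^{-\varepsilon/4})$. On this event the set $\mathcal B=\{z\in\mathbb D:\sigma_{\min}\le\eta_0\}$ has area $O(N^{-\varepsilon/4})$. Its complement contributes at most $N^{-\varepsilon/4}$ to (22). Moreover, some $z_*\in\mathbb D\setminus\mathcal B$ has $Y\le1$.

To handle $\mathcal B$, we use a standard fact. If $v\le0$ is subharmonic on $4\mathbb D$ and $z_*\in\mathbb D$, then $\|v\|_{L^2(\mathbb D)}\lesssim|v(z_*)|$. This follows from the Riesz representation on $3\mathbb D$, Harnack's inequality, and the bound $\|g(\cdot,y)\|_{L^2(\mathbb D)}\lesssim g(z_*,y)$ for the Green function $g$.

On $4\mathbb D$, the function $Tu(\lambda)$ is within $O(1)$ of an affine function $a(z)$. By Proposition 6, with overwhelming probability $|L(\lambda,\eta_0)-a|\le N^{\varepsilon/100}$ there. Apply the fact to $v=L(\lambda,0)-a-N^{\varepsilon/100}$. We obtain

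$$\|L(\cdot,\eta_0)-L(\cdot,0)\|_{L^2(\mathbb D)}\lesssim N^{\varepsilon/100}.$$

By Cauchy–Schwarz, $\mathcal B$ contributes $O(N^{-\varepsilon/8+\varepsilon/100})$ to (22). This proves (22), and hence (1).

### Polynomial $F$

We use the following result of Tao and Vu [TV1, Theorem 2.1].

> Let $X$ be $N\times N$ with i.i.d. entries of a fixed law with finite nonzero variance. For all $C_1,D>0$ there is $C_2$ such that $\mathbb P(\|(X+A)^{-1}\|\ge N^{C_2})\lesssim N^{-D}$ for every deterministic $A$ with $\|A\|\le N^{C_1}$.

Now $B$ is untruncated. Fix $w=w_r$ and put $\lambda_0=w/\sqrt N$. Apply the result to each $X_j$. Then apply it, conditionally on the other factors, to $X_1-w^n(X_2\cdots X_n)^{-1}$ and to its cyclic analogues. This bounds the inverses of all diagonal blocks of $B^n-\lambda_0^n$. Also $\log(1+\|B\|)\prec1$ by Markov's inequality. Since

$$(B-\lambda_0)^{-1}=\sum_{k<n}\lambda_0^kB^{n-1-k}(B^n-\lambda_0^n)^{-1},$$

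we get $\log\big(1+\sigma_{\min}(B-\lambda_0)^{-1}\big)\prec1$.

Truncation affects $k$ or more entries with probability at most $(CN^{-\delta})^k$. So by (F4), the estimates

$$\sup_\lambda|L(\lambda,1/N)-Tu(\lambda)|\prec1,\qquad\#\{\sigma_a\le t\}\prec1+Nt$$

remain true without truncation. It follows that $L(\lambda_0,0)-Tu(\lambda_0)\prec1$. We also have $L(\lambda,0)\le L(\lambda,1/N)$ for all $\lambda$. Jensen's formula on $w+2\mathbb D$ now gives

$$\#\{a:\zeta_a\in w+\mathbb D\}\prec1 .$$

Thus $\mathcal N_r\prec1$, while $|\mathcal N_r|\lesssim N$ always. Cut a polynomial $F$ off smoothly at $|x|=N^{\varepsilon'}$ and apply (1). For small enough $\varepsilon'$ the error is $O(N^{-c/2})$. Renaming $c$ completes the proof. ∎

## 7. Proof of Theorem 2

Again we may assume that $B$ is a hybrid. Take $M=B-Z_\circ$. By (10), whenever $M$ is invertible, the $(1,1)$ block of $N^{-1}M^{-1}$ is $N^{-1/2}P^{-1}$.

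Let $\mathsf K_\eta$ be the $(1,1)$ block of $N^{-1}R(Z_\circ,\eta)$. Put $g_r(x)=f_r(x^{-2})$, with $g_r(0)=0$. This function is smooth, even, and constant near infinity. Define

$$\Psi_r(\mathsf K)=\frac12\operatorname{Tr}g_r\begin{pmatrix}0&\mathsf K\\\mathsf K^*&0\end{pmatrix},\qquad\text{so that}\qquad\mathcal N_r=\Psi_r(N^{-1/2}P^{-1}).$$

By Fourier inversion and Duhamel's formula, the $k$-th derivative of $\Psi_r$ in directions $Y_1,\dots,Y_k$ is $O(\prod_l\|Y_l\|_1)$. Here $\|\cdot\|_1$ is the trace norm.

**Claim.** Proposition 7 also holds when each $\ell_r$ is either $\Psi_r(\mathsf K_{\eta_0})$ or $Y(Z_\circ)$.

*Proof.* These functions are invariant under block unitary conjugation. A derivative of $G$ in entries of $M$ is a sum of boundedly many rank-one matrices $Ge_xe_y^{\mathsf T}G$, multiplied by entries of $G$. So the derivatives of $\mathsf K_{\eta_0}$ have trace norm $O(\Gamma^C)$. Hence $[\Phi]\lesssim N^{C\tau}$, and (14) and (15) hold as before.

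The operator $\mathcal R$ is the derivative in the direction $E_{ii}M+(Z_\circ)_{ii}E_{ii}$. The second part has coefficient at most $N^{-1/2}$. In the direction $E_{ii}M$, (2) and (3) give

$$dL=2-2\eta V_{ii},\qquad dR=-RE_{ii}+2\eta RE_{ii}V .$$

The constant $2$ cancels in $Y$. The matrix $dR$ and its derivatives have trace norm $O(\sqrt N\,\Gamma^C)$. Therefore $\mathcal R\Phi$ and its first two derivatives are $O(N^{-1/2+C\tau})$ with overwhelming probability. By (15),

$$\mathbb E\Delta^2\Phi\approx\mathbb E\Delta(\mathcal R-2)\Phi\approx-2\,\mathbb E\Delta\Phi\approx-2\,\mathbb E\mathcal R\Phi\approx0 .$$

This gives (13), and Lemma 5 proves the claim. ∎

Take $\tau$ and $\varepsilon$ as in Section 6. By the claim, (23) holds for $B$ at $Z=Z_\circ$. Hence $\sigma_{\min}(M)>N^{-1-\tau}$ with probability $1-O(N^{-\varepsilon/2})$. On this event, with $\eta_1=N^{-1-2\tau}$, (12) gives

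$$\|\mathsf K_{\eta_1}-N^{-1/2}P^{-1}\|_1\le\frac{\eta_1^2}N\sum_a\sigma_a^{-3}\prec N^{-\tau}.$$

So $\mathcal N_r-\Psi_r(\mathsf K_{\eta_1})\prec N^{-\tau}$ on this event. Applying the claim with $2\tau=\tau_0$ in place of $\tau$ proves Theorem 2. ∎
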